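\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\N}{\mathcal N}

\begin{document}

\title[Long time solutions]{Long time solutions to the normalized Ricci flow equation without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Fang--Zhang--Zhang classification of non-singular solutions of the normalized Ricci flow to all solutions on a closed $n$-manifold $M$ that exist for all time. No curvature bound is assumed. If the underlying Ricci flow becomes extinct, then $\pi_1(M)$ is finite. Otherwise the solution collapses or has a singular Einstein limit, and the collapsed part is covered with multiplicity at most $n$ by virtually nilpotent sets. The main tool is a Margulis lemma that holds for every Ricci flow on a closed manifold. In dimension $4$, if the flow does not become extinct and the scalar curvature has a sublinear upper bound in time, we prove
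$$2\chi(M)-3|\tau(M)|\ge \frac{1}{14\pi^2}\|M\|,$$
where $\|M\|$ is the simplicial volume. This implies a conjecture of Fang, Zhang and Zhang, who proposed the constant $1/(1296\pi^2)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge3$. We study the normalized Ricci flow
\begin{equation}\label{nrf}
\frac{\partial}{\partial s}\hat g=-2Ric+\frac{2r}{n}\hat g,\qquad \Vol(M,\hat g(s))=1,
\end{equation}
where $r$ is the average of the scalar curvature $\hat R$ of $\hat g$. A solution defined for all $s\in[0,\infty)$ is a \emph{long time solution}. It is \emph{non-singular} if in addition its curvature tensor is uniformly bounded.

Non-singular solutions were classified by Hamilton \cite{H} in dimension $3$ and by Fang, Zhang and Zhang \cite[Theorem 1.1]{FZZ} in higher dimensions. Such a solution collapses, or has as a limit a shrinking soliton, a Ricci flat metric or a negative Einstein metric. The curvature bound supplies the limits, and through the $F$-structures of Cheeger and Gromov \cite{CG} it gives topological meaning to collapse. Bamler \cite{Ba1,Ba2,Ba3} has since constructed limits with no curvature bound. They may be singular in codimension $4$, and he obtains from them a thick-thin decomposition of any immortal flow, with Einstein thick part. For $n\ge4$ his description of the thin part says that it is locally collapsed, but does not address its topology.

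Our main result supplies this topological information. Write $g(t)$, $t\in[0,T)$, for the unnormalized Ricci flow associated with a long time solution, and $V(t)$ for its volume. Thus $\hat g=V^{-2/n}g$ and $ds=V^{-2/n}dt$. The function
$$\Theta(t)=t^{-n/2}V(t)$$
is non-increasing, and when $T=\infty$ we call its limit $\Theta_\infty$. We say that the solution \emph{collapses} if
$$\liminf_{s\to\infty}\ \sup_{x\in M}\Vol B_{\hat g(s)}(x,1)=0.$$
A \emph{nilpotent cover} of a compact set $X\subset M$ is a finite cover by relatively open sets $U_i$ such that no point lies in more than $n$ of them, and the image of $\pi_1(U_i,x)\to\pi_1(M,x)$ is virtually nilpotent for all $i$ and all $x\in U_i$. The restriction lies in the multiplicity: covers of multiplicity $n+1$ always exist.

\begin{theorem}\label{main}
Every long time solution to \eqref{nrf} on $M$ satisfies exactly one of the following.
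\begin{itemize}
\item[(1.1.1)] $T<\infty$. Then $\pi_1(M)$ is finite, and the flow has a singular shrinking soliton as a blow-up limit at time $T$.
\item[(1.1.2)] $T=\infty$ and the solution collapses. Then $M$ has a nilpotent cover.
\item[(1.1.3)] $T=\infty$, the solution does not collapse, and $\Theta_\infty=0$. Then it has a singular Ricci flat limit, and $M$ has a nilpotent cover.
\item[(1.1.4)] $T=\infty$, the solution does not collapse, and $\Theta_\infty>0$. Then it has a singular negative Einstein limit. There is $\delta>0$ such that for all large $s$ the thin part $\{x:\Vol B_{\hat g(s)}(x,1)\le\delta\}$ has a nilpotent cover.
\end{itemize}
\end{theorem}

Singular limits are defined in \S2. The limits in (1.1.1) and (1.1.4) are due to Bamler, and the one in (1.1.3) follows from his theory after a choice of times. The new assertions are the topological ones. For non-singular solutions the four cases correspond to those of \cite{FZZ}, whose two negative Einstein cases are merged here.

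The multiplicity $n$ cannot be lowered. If $N$ is a closed oriented hyperbolic $(n-1)$-manifold, the product solution on $S^1\times N$ collapses. A cover of smaller multiplicity would restrict to a nilpotent cover of $N$, contradicting $\|N\|>0$ by Gromov's vanishing theorem \cite{Gr}.

\begin{corollary}\label{cor1}
Suppose that $M$ is oriented with $\|M\|>0$, or that $M$ is aspherical with $\chi(M)\ne0$. Then every long time solution on $M$ satisfies (1.1.4).
\end{corollary}

In dimension $4$, \cite[Theorem 1.2]{FZZ} states that a manifold with a non-singular solution admits a shrinking soliton, or admits an $F$-structure of positive rank, or satisfies $2\chi\ge3|\tau|$. Conjecture 1.8 of that paper proposes that the last alternative can be strengthened to $2\chi-3|\tau|\ge\|M\|/(1296\pi^2)$; see also \cite{BI}. We prove more, under a one-sided hypothesis that allows the scalar curvature to be unbounded. Put $\hat R_+=\max\{\hat R,0\}$.

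\begin{theorem}\label{four}
Let $\hat g(s)$ be a long time solution on a closed connected oriented $4$-manifold $M$. Assume that for some $p\in(2,\infty]$,
\begin{equation}\label{hyp}
\|\hat R_+\|_{L^p(\hat g(s))}=o(s^{1-2/p})\qquad\text{as }s\to\infty.
\end{equation}
Then one of the following holds.
\begin{itemize}
\item[(1.3.1)] $T<\infty$, and $\pi_1(M)$ is finite.
\item[(1.3.2)] $T=\infty$, and
$$2\chi(M)-3|\tau(M)|\ \ge\ \frac{\Theta_\infty}{24\pi^2}\ \ge\ \frac{1}{14\pi^2}\|M\|.$$
\end{itemize}
\end{theorem}

For $p=\infty$ the hypothesis reads $\max\hat R_+=o(s)$. The first inequality in (1.3.2) is an equality for hyperbolic metrics. The constant $1/(14\pi^2)$ appears to be new even for Einstein metrics, where the best we know of is Kotschick's $1/(81\pi^2)$ \cite{Ko}.

Let $\lambda(g)$ be the lowest eigenvalue of $-4\triangle+R$, and let $\overline\lambda_M$ be the supremum of $\lambda$ over metrics of unit volume.

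\begin{corollary}\label{cor2}
Under the hypotheses of Theorem \ref{four}:
\begin{itemize}
\item[(a)] $\chi(M)\ge\|M\|/(28\pi^2)$.
\item[(b)] If $\overline\lambda_M\le0$, then (1.3.2) holds and $2\chi(M)-3|\tau(M)|\ge\overline\lambda_M^2/(96\pi^2)$.
\item[(c)] If the solution is non-singular, then $M$ admits a shrinking Ricci soliton or (1.3.2) holds. In particular \cite[Conjecture 1.8]{FZZ} is true.
\end{itemize}
\end{corollary}

The last inequality in (b) was known for uniformly bounded $|\hat R|$, by \cite{FZZ} when $\overline\lambda_M<0$ and by Zhang and Zhang \cite{ZZ} when $\overline\lambda_M=0$.

These results rest on two theorems about arbitrary Ricci flows. In the first, the time for which the flow has existed takes the place of a lower curvature bound. Let $B(x,t,\ell)$ denote the open ball of radius $\ell$ for $g(t)$, with volume measured by $g(t)$.

\begin{theorem}\label{marg}
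There are $\varepsilon_n,\delta_n\in(0,1)$ such that every Ricci flow on $M\times[0,t]$ has the following properties.
\begin{itemize}
\item[(1.5.1)] For each $x\in M$, the loops at $x$ of $g(t)$-length at most $\varepsilon_n\sqrt t$ generate a virtually nilpotent subgroup of $\pi_1(M,x)$.
\item[(1.5.2)] For $0<\ell\le\sqrt t$, the set $\{x:\Vol B(x,t,\ell)\le\delta_n\ell^n\}$ has a nilpotent cover.
\end{itemize}
\end{theorem}

Under a lower Ricci bound, the Margulis lemma is due to Kapovitch and Wilking \cite{KW}. We follow the later approach of Breuillard, Green and Tao \cite{BGT} through approximate groups. The idea of counting deck transformations near the center of a heat kernel comes from Bamler \cite{Ba4}, who used it for non-collapsed ancient flows. The step from (1.5.1) to (1.5.2) is modeled on Gromov's isolation theorem \cite{Gr}.

\begin{theorem}\label{simp}
If $M$ is oriented, every Ricci flow on $M\times[0,t]$ satisfies
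$$\|M\|\le\sqrt{\frac{n!}{n+1}}\ \frac{V(t)}{(2t)^{n/2}}.$$
\end{theorem}

A recent preprint \cite{OA} establishes Gromov's inequality $\int_M R_-^{n/2}\,dv\ge a_n\|M\|$ for all metrics, with an unspecified $a_n>0$. As $R\ge-n/(2t)$, this gives Theorem \ref{simp} up to the value of the constant. The value is what the conjecture of \cite{FZZ} requires, and our proof does not use \cite{OA}. It applies the smoothing method of Gromov \cite{Gr}, in the $L^2$ form of Besson, Courtois and Gallot \cite{BCG}, to the heat kernel of the flow.

Two questions remain unsettled here. We do not prove the Hitchin--Thorpe inequality in case (1.3.1), where it is open already for shrinking solitons (see \cite{CW} for partial results). Nor do we remove \eqref{hyp}. Following a hope expressed in \cite{ZZ}, we record

\begin{conjecture}
Theorem \ref{four} holds without the assumption \eqref{hyp}.
\end{conjecture}

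In \S2 we deduce Theorem \ref{main} and Corollary \ref{cor1} from Theorem \ref{marg}. In \S3 we turn to dimension $4$ and prove Theorem \ref{four} and Corollary \ref{cor2}, using Theorem \ref{simp}. Theorem \ref{marg} is proved in \S4 and Theorem \ref{simp} in \S5.

\section{Proof of Theorem \ref{main}}

Along the unnormalized flow $\partial_tg=-2Ric$, the maximum principle gives $R\ge-n/(2t)$. For $s>0$ set
$$\rho=-\frac n2\Theta^{2/n},\qquad S=\hat R-\rho\ge0,\qquad m=\int_MS\,dv_{\hat g}=r-\rho.$$
From $V'=-\int_MR\,dv$ and $ds=V^{-2/n}dt$ we get
\begin{equation}\label{theta}
\frac{d}{ds}\log\Theta=-m,\qquad \frac{d}{ds}\log t=\Theta^{2/n}.
\end{equation}

Let $\pi:\tilde M\to M$ be the universal cover, with the lifted flow and deck group $\Gamma$. We recall some estimates from \cite{Ba1}. They hold on $\tilde M$ as well as on $M$, since the lifted flow is complete with bounded curvature on compact time intervals \cite[Appendix A]{Ba4}.

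Let $K(x,t;\cdot,t-\ell^2)$ be the conjugate heat kernel based at $(x,t)$, and let $\nu$ be the probability measure $K\,dv_{t-\ell^2}$. The pointed Nash entropy is the scale invariant quantity
$$\N_{x,t}(\ell^2)=-\int\log K\,d\nu-\frac n2\log(4\pi\ell^2)-\frac n2 .$$
Put $H=(n-1)\pi^2/2+4$. A point $z$ is a \emph{center} of $(x,t)$ at time $t-\ell^2$ if $\int d_{t-\ell^2}^2(z,\cdot)\,d\nu\le H\ell^2$. Deck transformations take centers to centers. So does $\pi$, because it is $1$-Lipschitz and pushes the kernel measure of $\tilde M$ to that of $M$. For $0<\ell^2\le t$:
\begin{itemize}
\item[(B1)] Centers exist. If $z,z'$ are centers of $(x,t),(x',t)$ at time $t-\ell^2$, then $d_{t-\ell^2}(z,z')\le d_t(x,x')+2\sqrt H\ell$ \cite[Lemma 2.7, Proposition 3.12]{Ba1}.
\item[(B2)] $\N_{x,t}(\ell^2)$ is non-increasing in $\ell$. On $M$ it is at least $\mu(g(0),t)$, where $\mu$ is Perelman's functional \cite[Proposition 5.2]{Ba1}.
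\end{itemize}
If $4\ell^2\le t$, then $\ell^2R\ge-n$ during $[t-2\ell^2,t]$. In that case the following hold for any center $z$ of $(x,t)$ at time $t-\ell^2$, with positive constants depending only on $n$ and the indicated parameter:
\begin{itemize}
\item[(B3)] $\N_{z,t-\ell^2}(\ell^2)\le\N_{x,t}(2\ell^2)+C$ \cite[Corollary 5.11]{Ba1}.
\item[(B4)] $\Vol B(z,t-\ell^2,\sqrt{2H}\ell)\ge c\,e^{\N_{x,t}(\ell^2)}\ell^n$ \cite[Theorem 6.2]{Ba1}.
\item[(B5)] $\Vol B(x,t,L\ell)\le C(L)\,e^{\N_{x,t}(\ell^2)}\ell^n$ for $L\ge1$ \cite[Theorem 8.1]{Ba1}.
\end{itemize}
We abbreviate $a=\sqrt{2H}\ell$. Since $H\ge4$, (B1) implies
\begin{equation}\label{step}
d_t(x,x')\le\ell\quad\Longrightarrow\quad d_{t-\ell^2}(z,z')\le2a.
\end{equation}

We also need Bamler's compactness and regularity theorem, \cite{Ba2} and \cite[\S2.1]{Ba3}.
\begin{itemize}
\item[(B6)] Let $g_k$ be Ricci flows on $M\times(-T_k,0]$ with $T_k\to T_\infty\in(0,\infty]$. Suppose $\N_{x_k,0}(\ell^2)\ge-Y$ for fixed $Y$ and $\ell^2\in(0,T_\infty)$. Then a subsequence, based at $(x_k,0)$, $\mathbb F$-converges to a metric flow. For $t\in(-T_\infty,0)$ the limit is a smooth Ricci flow spacetime on an open dense set $\mathcal R$, whose complement has parabolic Minkowski codimension at least $4$. The convergence is smooth on $\mathcal R$.
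\end{itemize}

\begin{definition}
A \emph{singular limit} of a long time solution is a limit as in (B6) of the flows
\begin{equation}\label{resc}
g_k(t)=V(t_k)^{-2/n}\,g\big(t_k+V(t_k)^{2/n}t\big),\qquad t_k\to\infty,
\end{equation}
whose final time slices are the normalized metrics $\hat g(s_k)$. It is Ricci flat, or negative Einstein, if this is true of the time slices of $\mathcal R$.
\end{definition}

We begin with $T<\infty$. The exponent in the next proposition is attained by the product flow on $S^1\times S^{n-1}$.

\begin{proposition}\label{ext}
Let $g(t)$ be a Ricci flow on $M\times[0,T)$ with $T<\infty$. If $\pi_1(M)$ is infinite, then there is $c>0$ such that $V(t)\ge c(T-t)^{(n-1)/2}$ for all $t$ close to $T$.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $g(0)$ and $T$, but not on $t$. Fix $t\ge2T/3$ and put $\ell^2=(T-t)/2$. For each $x\in\tilde M$ choose a center $z(x)$ of $(x,t+\ell^2)$ at time $t$. As $\Gamma$ acts freely, we can arrange $z(\gamma x)=\gamma z(x)$. Fix $x_0$, and set
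$$z_0=z(x_0),\qquad D=\sup_{x\in\tilde M}d_t\big(\pi z_0,\pi z(x)\big).$$
By \eqref{step} and the connectedness of $\tilde M$, any two of the points $z(x)$ are joined by a chain of such points with steps of length at most $2a$.

We first bound $V(t)$ from below in terms of $D$. For each integer $j\ge0$ with $4ja<D$, a chain provides a point $\pi z(x)$ whose distance from $\pi z_0$ lies in $[4ja,4ja+2a]$. The balls of radius $a$ about these points are disjoint, and there are at least $D/(4a)$ of them. The function $\mu(g(0),\cdot)$ is bounded below on $[2T/3,T]$. So by (B2) and (B4) on $M$, each ball has volume at least $c\ell^n$. Hence
\begin{equation}\label{VD}
V(t)\ge c\,\ell^{n-1}D.
\end{equation}

Next put $d=2D+2a$ and $\Sigma=\{\gamma\in\Gamma:d_t(z_0,\gamma z_0)\le d\}$. This set generates $\Gamma$. Indeed, given $\gamma$, take a chain $z_0,z_1,\dots,z_k=\gamma z_0$ as above. Choose $\gamma_i$ with $d_t(z_i,\gamma_iz_0)\le D$, $\gamma_0=1$ and $\gamma_k=\gamma$. Then each $\gamma_i^{-1}\gamma_{i+1}$ lies in $\Sigma$. Since $\Sigma$ is symmetric, contains $1$ and generates an infinite group, $|\Sigma^k|\ge k+1$ for every $k\ge0$.

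Take $k=\lfloor1/d\rfloor$, and let $w$ be a center of $(z_0,t)$ at time $0$. For $\gamma\in\Sigma^k$ we have $d_t(z_0,\gamma z_0)\le1$, so (B1) gives
$$d_0(w,\gamma w)\le1+2\sqrt{HT}.$$
By compactness of $M$, the number of such $\gamma$ is at most some $N_0$ independent of $w$. Therefore $1/d<k+1\le N_0$. Since $a\to0$ as $t\to T$, we get $D\ge1/(4N_0)$ for $t$ close to $T$. Now apply \eqref{VD}.
\end{proof}

For the rest of the argument the flow is immortal.

\begin{proposition}\label{thin}
Suppose $T=\infty$. There is $\delta>0$ such that $\{x:\Vol B_{\hat g(s)}(x,1)\le\delta\}$ has a nilpotent cover for all large $s$. If the solution collapses or $\Theta_\infty=0$, then $M$ has a nilpotent cover.
\end{proposition}

\begin{proof}
Let $\theta=\min\{1,\Theta(1)^{-1/n}\}$ and $\delta=\delta_n\theta^n$. For $t\ge1$ the radius $\ell=\theta V(t)^{1/n}$ is at most $\sqrt t$. If $\Vol B_{\hat g(s)}(x,1)\le\delta$, then
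$$\Vol B(x,t,\ell)\le\delta V(t)=\delta_n\ell^n.$$
So the first claim follows from (1.5.2). If the solution collapses, the set in question is all of $M$ for some large $s$. If $\Theta_\infty=0$, apply (1.5.2) with $\ell=\sqrt t$ at a time when $\Theta(t)\le\delta_n$.
\end{proof}

To find Einstein limits we need times at which $m$ is small. The following lemma will be used again in \S3.

\begin{lemma}\label{times}
If $T=\infty$, there are $\alpha_k\to\infty$ with $\int_{\alpha_k}^{2\alpha_k}m\,ds\le n$.
\end{lemma}

\begin{proof}
Suppose not. By \eqref{theta}, $\Theta^{2/n}$ then drops by a factor of at least $e^{2}$ whenever a large value of $s$ is doubled. Since $\Theta$ is monotone and $e^2>2$, this gives $\int_1^\infty\Theta^{2/n}ds<\infty$. By \eqref{theta} again, $t$ stays bounded, a contradiction.
\end{proof}

\begin{proposition}\label{ein}
Suppose that $T=\infty$ and the solution does not collapse. Then it has a singular limit, which is Ricci flat if $\Theta_\infty=0$ and negative Einstein if $\Theta_\infty>0$.
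\end{proposition}

\begin{proof}
Divide $[\alpha_k,2\alpha_k]$ into $\lfloor\sqrt{\alpha_k}\rfloor$ equal intervals. Among these we can select $J_k$ so that $|J_k|\to\infty$ and $\int_{J_k}m\,ds\to0$. Let $s_k$ be the right endpoint of $J_k$ and $t_k$ the corresponding unnormalized time. The flow $g_k$ in \eqref{resc} is defined on $[-T_k,0]$, where
$$T_k=\Theta(t_k)^{-2/n}\longrightarrow T_\infty=\Theta_\infty^{-2/n}\in(0,\infty].$$
As the solution does not collapse, there are $\kappa>0$ and points $x_k$ with $\Vol B_{g_k(0)}(x_k,1)\ge\kappa$ for large $k$. Fix $\ell\in(0,1]$ with $4\ell^2\le\inf_kT_k$. Then (B5) with $L=1/\ell$ bounds $\N_{x_k,0}(\ell^2)$ from below, and (B6) gives a singular limit.

Let $I_k=[-b_k,0]$ be the time interval of $g_k$ that corresponds to $J_k$, and let $V_k(t)$ be the volume of $g_k(t)$. By \eqref{theta}, uniformly on $I_k$,
$$V_k(t)=(1+o(1))(1+t/T_k)^{n/2}.$$
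Since $\int_{I_k}V_k^{-2/n}dt=|J_k|\to\infty$, it follows that $b_k\to T_\infty$. Moreover,
$$\int_{I_k}\int_M\Big(R_{g_k}+\frac{n}{2(t+T_k)}\Big)dv\,dt=\int_{J_k}V_k\,m\,ds\longrightarrow0.$$
The integrand on the left is non-negative and the convergence is smooth on $\mathcal R$. Hence $R=-n/(2(t+T_\infty))$ on $\mathcal R$, which is to be read as $0$ if $T_\infty=\infty$. The equation $\partial_tR=\triangle R+2|Ric|^2$ now gives $|Ric|^2=R^2/n$, that is, $Ric=\frac Rng$ on $\mathcal R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The four cases are exhaustive and mutually exclusive. Suppose $T<\infty$. For a long time solution, $\int_0^TV^{-2/n}dt=\infty$. If $\pi_1(M)$ were infinite, Proposition \ref{ext} would bound the integrand near $T$ by $C(T-t)^{-(n-1)/n}$, which is integrable. So $\pi_1(M)$ is finite. The flow cannot be continued past $T$, and by \cite[\S2]{Ba3} the tangent flows at the first singular time of a closed Ricci flow are singular shrinking solitons. This proves (1.1.1). The other cases follow from Propositions \ref{thin} and \ref{ein}.
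\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Under either hypothesis $\pi_1(M)$ is infinite, which excludes (1.1.1). In cases (1.1.2) and (1.1.3), $M$ has an open cover by amenable sets of multiplicity at most $n$. If $M$ is oriented, such a cover forces $\|M\|=0$ \cite[\S3.1]{Gr}. If $M$ is aspherical, it forces all $L^2$-Betti numbers to vanish \cite{Sa}, and so $\chi(M)=0$.
\end{proof}

\section{4-dimensional long time solutions}

In this section $n=4$, and integrals over $M$ refer to $\hat g(s)$. The argument refines those of \cite[\S3]{FZZ} and \cite{ZZ}. We replace their pointwise bound on $\hat R$ by interpolation against the decay given by Lemma \ref{times}.

Suppose $T=\infty$. Fix a smooth $\phi\ge0$ supported in $(1,2)$ with $\int\phi=1$. With $\alpha_k$ from Lemma \ref{times}, write
$$\langle f\rangle_k=\frac1{\alpha_k}\int f(s)\,\phi(s/\alpha_k)\,ds .$$
Then $\langle m\rangle_k\le C/\alpha_k$. The function $\rho=-2\Theta^{1/2}$ is bounded for $s\ge1$, and $\rho^2\to4\Theta_\infty$. Put $\sigma(s)=\int_M(\hat R-r)^2dv$.

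\begin{lemma}\label{var}
If $T=\infty$ and \eqref{hyp} holds, then $\langle\sigma\rangle_k\to0$.
\end{lemma}

\begin{proof}
Let $\beta=(p-2)/(p-1)$, with $\beta=1$ if $p=\infty$. Since $\sigma$ is the variance of $S$, H\"older's inequality gives
$$\sigma\le\int_MS^2dv\le m^\beta\,\|S\|_{L^p}^{2-\beta}.$$
We have $0\le S\le\hat R_++|\rho|$ and $(1-2/p)(2-\beta)=\beta$. So \eqref{hyp} yields $\|S\|_{L^p}^{2-\beta}=o(s^\beta)$. By Jensen's inequality,
$$\langle\sigma\rangle_k\le o(\alpha_k^\beta)\,\langle m\rangle_k^\beta=o(1).\qedhere$$
\end{proof}

\begin{lemma}\label{ht}
If $T=\infty$ and \eqref{hyp} holds, then $2\chi(M)-3|\tau(M)|\ge\Theta_\infty/(24\pi^2)$.
\end{lemma}

\begin{proof}
Let $Ric^\circ$ be the traceless Ricci tensor. Under \eqref{nrf},
$$\partial_s\hat R=\triangle\hat R+2|Ric^\circ|^2+\tfrac12\hat R(\hat R-r),\qquad\partial_s\,dv=(r-\hat R)\,dv.$$
Hence $r'=2\int_M|Ric^\circ|^2dv-\sigma/2$. Substituting this into the Gauss--Bonnet and signature formulas \cite[Chapter 6]{Be}, we find
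\begin{align*}
4\pi^2(2\chi\pm3\tau)&=\int_M\Big(2|W^\pm|^2+\frac{\hat R^2}{24}-\frac{|Ric^\circ|^2}2\Big)dv\\
&=2\int_M|W^\pm|^2dv+\frac{r^2}{24}-\frac{\sigma}{12}-\frac{r'}4 .
\end{align*}
Now apply $\langle\cdot\rangle_k$. Since $r^2\ge\rho^2+2\rho m$, we have $\liminf\langle r^2\rangle_k\ge4\Theta_\infty$. Integration by parts gives
$$|\langle r'\rangle_k|\le\frac C{\alpha_k^2}\int_{\alpha_k}^{2\alpha_k}(|\rho|+m)\,ds\longrightarrow0.$$
With Lemma \ref{var} we obtain $4\pi^2(2\chi\pm3\tau)\ge\Theta_\infty/6$ for both signs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
If $T<\infty$, use Theorem \ref{main}. If $T=\infty$, Lemma \ref{ht} gives the first inequality of (1.3.2). Letting $t\to\infty$ in Theorem \ref{simp} gives $\|M\|\le\sqrt{3/10}\,\Theta_\infty$. The second inequality follows because $24\sqrt{3/10}<14$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
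If $\pi_1(M)$ is finite, then $\chi(M)\ge2$ and $\|M\|=0$. Together with (1.3.2) this proves (a).

Suppose $T<\infty$. Since $\Theta$ is monotone and $\int_0^TV^{-1/2}dt=\infty$, we have $V(t)\to0$. By a lemma of Z.~Zhang \cite[Lemma 2.1]{ZZ}, a Ricci flow along which $\lambda\le0$ satisfies $V(t)\ge c_1e^{-c_2t}$ with $c_1,c_2>0$. Hence $\lambda>0$ at some time. A non-singular solution with $\lambda>0$ at some time subconverges to a shrinking soliton on $M$ \cite[Proposition 2.2]{FZZ}. This proves (c).

The same observation shows that $\overline\lambda_M\le0$ forces $T=\infty$. In that case
$$\rho\le\min\hat R\le\lambda(\hat g(s))\le\overline\lambda_M\le0.$$
So $4\Theta_\infty\ge\overline\lambda_M^2$, and (b) follows from (1.3.2).
\end{proof}

\section{Proof of Theorem \ref{marg}}

We use two results from outside Ricci flow.
\begin{itemize}
\item[(G)] For each $\Lambda\ge1$ there is an integer $\Lambda'$ with the following property. Let $G$ be a group generated by a finite symmetric set $\Sigma\ni1$. If some finite set $A\subset G$ satisfies $\Sigma^{\Lambda'}\subset A$ and $|A^2|\le\Lambda|A|$, then $G$ is virtually nilpotent \cite[Corollary 11.2]{BGT}.
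\item[(W)] There is $\eta_n>0$ with the following property. Let $X$ be a compact metric space in which every ball of radius $b$ has $n$-dimensional Hausdorff content at most $\eta_nb^n$. Then the Uryson $(n-1)$-width of $X$ is at most $b$. In particular $X$ has a finite open cover of multiplicity at most $n$ by sets of diameter less than $2b$. See \cite{LLNR,Pa}; the Riemannian case is due to Guth \cite{Gu}.
\end{itemize}

By scaling we may assume $t=1$. We have no Bishop--Gromov inequality for the time slices of $\tilde M$. The next lemma is a substitute, valid at a center and above a fixed scale. Its constant does not depend on how collapsed $\tilde M$ is, because the entropy cancels.

\begin{lemma}\label{growth}
Let $x\in\tilde M$, and let $z$ be a center of $(x,1)$ at time $t_1=1-\ell^2$. If $a=\sqrt{2H}\ell\le b\le1/4$, then
$$\Vol B(z,t_1,b)\le C(n)\,(b/a)^n\Vol B(z,t_1,a).$$
\end{lemma}

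\begin{proof}
We have $\ell\le b$, $4\ell^2\le1$ and $4b^2\le t_1$. By (B2), (B3) and (B2) again,
$$\N_{z,t_1}(b^2)\le\N_{z,t_1}(\ell^2)\le\N_{x,1}(2\ell^2)+C\le\N_{x,1}(\ell^2)+C.$$
So (B5) at $(z,t_1)$, with $L=1$ and radius $b$, gives
$$\Vol B(z,t_1,b)\le Ce^{\N_{x,1}(\ell^2)}b^n.$$
On the other hand $\Vol B(z,t_1,a)\ge c\,e^{\N_{x,1}(\ell^2)}\ell^n$ by (B4).
\end{proof}

Keep $x$, $z$, $\ell$, $a$ and $t_1$ as in the lemma. The loops at $\pi(x)$ of $g(1)$-length at most $\ell$ represent the elements of
$$\Sigma=\{\gamma\in\Gamma:d_1(x,\gamma x)\le\ell\}.$$
Let $G$ be the subgroup generated by $\Sigma$, and for $j\ge0$ let
$$A_j=\{\gamma\in G:d_{t_1}(z,\gamma z)\le2^{j+1}a\}.$$
These sets are finite and symmetric, and $A_j^2\subset A_{j+1}$. Since $\gamma z$ is a center of $(\gamma x,1)$, \eqref{step} gives $\Sigma\subset A_0$. Therefore
\begin{equation}\label{pow}
\Sigma^{2^j}\subset A_j.
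\end{equation}

\begin{lemma}\label{count}
There is $C_1=C_1(n)$ such that $|A_j|\le C_12^{nj}|A_0|$ whenever $2^{j+2}a\le1/4$.
\end{lemma}

\begin{proof}
Let $E\subset A_j$ be maximal with the property that the points $\gamma z$, $\gamma\in E$, have mutual $g(t_1)$-distances greater than $2a$. By maximality $A_j\subset EA_0$. The balls $B(\gamma z,t_1,a)$, $\gamma\in E$, are disjoint, have equal volume, and lie in $B(z,t_1,2^{j+2}a)$. Lemma \ref{growth} gives $|E|\le C(n)2^{n(j+2)}$.
\end{proof}

\begin{proof}[Proof of (1.5.1)]
Let $\Lambda=2^{2n+1}$, and let $\Lambda'$ be given by (G). Choose an integer $q\ge1$ with $2^q\ge\max\{\Lambda',C_1\}$. Define $\ell=\varepsilon_n$ by $2^{2q+2}a=1/4$. All these choices depend only on $n$.

If $|A_{j+1}|>\Lambda|A_j|$ for every $j$ with $q\le j<2q$, then
$$|A_{2q}|>\Lambda^q|A_q|\ge2^q\,2^{2nq}|A_0|\ge C_12^{2nq}|A_0|,$$
contrary to Lemma \ref{count}. So for some $j\ge q$ we have $|A_j^2|\le|A_{j+1}|\le\Lambda|A_j|$. By \eqref{pow}, $\Sigma^{\Lambda'}\subset A_j$. Hence $G$ is virtually nilpotent by (G).
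\end{proof}

\begin{proof}[Proof of (1.5.2)]
Now let $0<\ell\le1$ be arbitrary, and let $X=\{x\in M:\Vol B(x,1,\ell)\le\delta_n\ell^n\}$. The volume of an open ball is lower semicontinuous in its center, so $X$ is compact. Give $X$ the restriction of the distance $d_1$, and put $b=\varepsilon_n\ell/5$.

The ball of radius $b$ in $X$ about $x$ lies in $B(x,1,\ell)$. Hausdorff content is bounded by a dimensional multiple of Hausdorff measure, so the content of this ball is at most $C(n)\delta_n\ell^n$. For $\delta_n$ small in terms of $n$ this is at most $\eta_nb^n$. By (W), $X$ has a finite open cover of multiplicity at most $n$ by sets of diameter less than $2b$.

Let $U$ be one of these sets and $x\in U$. Then $U\subset B(x,1,2b)$. Cut a loop at $x$ in this ball into arcs of length at most $b$, and join their endpoints to $x$ by minimal geodesics. This writes the loop as a product of loops of length at most $5b\le\varepsilon_n$. By (1.5.1), the image of $\pi_1(U,x)$ is contained in a virtually nilpotent group, and so is virtually nilpotent.
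\end{proof}

\section{Proof of Theorem \ref{simp}}

We use the heat equation to construct an equivariant partition of unity on $\tilde M$ with small derivative. For a function $f$ on $\tilde M$ write $f_\gamma=f\circ\gamma^{-1}$. Inequality \eqref{fisher} below is a form of the Fisher information bound for the heat kernel of a Ricci flow (see \cite[\S4]{Ba1} and \cite{CK}). We include its short proof.

\begin{lemma}\label{part}
For each $\epsilon>0$ there is a smooth compactly supported $\psi\ge0$ on $\tilde M$ with
$$\sum_\gamma\psi_\gamma^2=1,\qquad F:=4\sum_\gamma d\psi_\gamma\otimes d\psi_\gamma\le\frac{1+\epsilon}{2t}\,g(t).$$
\end{lemma}

\begin{proof}
Choose a smooth compactly supported $\varphi\ge0$ with $\sum\varphi_\gamma=1$. Let $u$ be the bounded solution of $\Box u=0$ on $\tilde M\times[0,t]$ with initial value $\varphi$, where $\Box$ is the heat operator of the flow. Then $\sum u_\gamma=1$, and $u>0$ at time $t$.

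For finitely supported real coefficients $c_\gamma$, put $w=\sum c_\gamma u_\gamma$ and $y=\sum c_\gamma^2u_\gamma$. At time $0$ we have $w^2\le y$ by the Cauchy--Schwarz inequality. Write $t'\in[0,t]$ for the time variable. Along a Ricci flow the Bochner formula reads $\Box|\nabla w|^2=-2|\nabla^2w|^2$, so
$$\Box\big(2t'|\nabla w|^2+w^2-y\big)=-4t'|\nabla^2w|^2\le0.$$
The function in parentheses is bounded, and the flow is complete with bounded curvature. The maximum principle therefore gives $2t|\nabla w|^2\le y$ at time $t$.

Fix a point and a $g(t)$-unit vector $e$ there. Take $c_\gamma$ to be the value of $\partial_eu_\gamma/u_\gamma$ at that point and time $t$, for $\gamma$ in a finite set, and $c_\gamma=0$ otherwise. At that point $\partial_ew=y=\sum(\partial_eu_\gamma)^2/u_\gamma$, summed over the finite set, so $2ty^2\le y$. Exhausting $\Gamma$, we get
\begin{equation}\label{fisher}
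4\sum_\gamma\big(\partial_e\sqrt{u_\gamma}\big)^2=\sum_\gamma\frac{(\partial_eu_\gamma)^2}{u_\gamma}\le\frac1{2t}.
\end{equation}

It remains to cut off. Choose smooth compactly supported $\zeta_j:\tilde M\to[0,1]$ increasing pointwise to $1$, with $|\nabla\zeta_j|_{g(t)}\le1/j$. Define $\Psi_j:\tilde M\to\ell^2(\Gamma)$ by $\Psi_j=((\zeta_j\sqrt u)_\gamma)_{\gamma\in\Gamma}$, with $u$ taken at time $t$. By \eqref{fisher},
$$|\partial_e\Psi_j|\le(8t)^{-1/2}+1/j.$$
The functions $|\Psi_j|$ descend to continuous functions on $M$ that increase to $1$. They converge uniformly by Dini's theorem. Since $|\partial_e(\Psi_j/|\Psi_j|)|\le|\partial_e\Psi_j|/|\Psi_j|$, the function $\psi=\zeta_j\sqrt u/|\Psi_j|$ has the required properties for large $j$.
\end{proof}

By Gromov's duality principle and mapping theorem \cite[\S\S1.1, 3.1]{Gr}, $\|M\|$ is the supremum of $\langle[c],[M]\rangle$ over the alternating $\Gamma$-invariant cocycles $c:\Gamma^{n+1}\to[-1,1]$. Here $[c]$ is pulled back to $M$ by the classifying map. Given such a cocycle, put $p_\gamma=\psi_\gamma^2$ and
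$$\omega=\sum_{\gamma_0,\dots,\gamma_n}c(\gamma_0,\dots,\gamma_n)\,p_{\gamma_0}\,dp_{\gamma_1}\wedge\dots\wedge dp_{\gamma_n}.$$
The sum is locally finite and $\Gamma$-invariant, so $\omega$ descends to $M$. The functions $p_\gamma$ define an equivariant map from $\tilde M$ to the full simplex with vertex set $\Gamma$. Under this map $\omega$ is the pull-back of the Whitney form of $c$, whose integral over the face $(\gamma_0,\dots,\gamma_n)$ is $c(\gamma_0,\dots,\gamma_n)$. Thus $\omega$ represents $[c]$. This standard construction is also the starting point of \cite{OA}.

\begin{lemma}\label{det}
At every point, $|\omega|\le\sqrt{\frac{n!}{n+1}\det F}$, where the norm and determinant are taken with respect to $g(t)$.
\end{lemma}

\begin{proof}
Take an orthonormal basis $e_1,\dots,e_n$ at the point, and put
$$X_\gamma=(\psi_\gamma,2\partial_{e_1}\psi_\gamma,\dots,2\partial_{e_n}\psi_\gamma)^T\in\mathbb R^{n+1}.$$
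Then $\psi_\gamma X_\gamma=(p_\gamma,\partial_{e_1}p_\gamma,\dots,\partial_{e_n}p_\gamma)^T$. Expanding the determinant along its first row and using that $c$ is alternating, we get
$$(n+1)\,\omega(e_1,\dots,e_n)=\sum_{\gamma_0,\dots,\gamma_n}c(\gamma_0,\dots,\gamma_n)\,\psi_{\gamma_0}\cdots\psi_{\gamma_n}\det(X_{\gamma_0},\dots,X_{\gamma_n}).$$
Now use $|c|\le1$, $\sum\psi_\gamma^2=1$, the Cauchy--Schwarz inequality and the Cauchy--Binet formula:
$$(n+1)^2|\omega|^2\le\sum_{\gamma_0,\dots,\gamma_n}\det(X_{\gamma_0},\dots,X_{\gamma_n})^2=(n+1)!\,\det\sum_\gamma X_\gamma X_\gamma^T.$$
Since $\sum\psi_\gamma\,d\psi_\gamma=0$, the last matrix is block diagonal with blocks $1$ and $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simp}]
By Lemmas \ref{part} and \ref{det},
$$\langle[c],[M]\rangle=\int_M\omega\le\sqrt{\frac{n!}{n+1}}\Big(\frac{1+\epsilon}{2t}\Big)^{n/2}V(t).$$
Take the supremum over $c$ and let $\epsilon\to0$.
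\end{proof}

\end{document}
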